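\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=.95in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newtheorem*{note*}{Note}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\mathbf e}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Infinite topology and subquadratic volume growth]{Ricci-flat $4$-manifolds with infinite topology and subquadratic volume growth}
\author{Claude}
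\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We construct complete simply connected Ricci-flat $4$-manifolds with infinite second Betti number whose large balls satisfy
$$C^{-1}\frac{R^2}{\log R}\le \Vol B_R\le C\frac{R^2}{\log R}.$$
Subquadratic volume growth therefore forces neither finite curvature energy nor finite topological type. The earlier examples of infinite type known to us have at least cubic growth. At infinity, our metrics pass through infinitely many Kasner regimes, whose exponents follow any prescribed bounded orbit of the Belinskii-Khalatnikov-Lifshitz map. Each change of regime is produced by a doubly periodic layer of Riemannian Schwarzschild metrics.
\end{abstract}

\maketitle

\section*{Introduction}
\renewcommand{\thetheorem}{\Alph{theorem}}

Call $v\in\R^3$ a \emph{Kasner vector} if $v_1+v_2+v_3=|v|>0$. Its \emph{exponents} $p=v/|v|$ define the Ricci-flat metric
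\begin{equation}\label{eq:kasner}
dt^2+t^{2p_1}dx_1^2+t^{2p_2}dx_2^2+t^{2p_3}dx_3^2
\end{equation}
on $(1,+\infty)\times\mathbb T^3$. This end has quadratic volume growth and finite energy $\int|\Rm|^2$. The collapsed hyperk\"ahler ends of finite energy have growth of order $1$, $\frac43$, $2$ or $3$ by \cite{SZ24}, and finite energy implies finite topological type for all complete Ricci-flat four-manifolds by \cite[Corollary 1.4]{GI26}.

The known Ricci-flat four-manifolds of infinite topological type are much larger at infinity. The hyperk\"ahler examples of \cite{AKL89,Got94} have at least cubic volume growth, see \cite{Hat11}, and so do the periodic metrics of \cite{Mye87,KN94,KRWY}. This raises the question whether subcubic, or even subquadratic, volume growth forces finite energy. To our knowledge it was open, and we answer it negatively.

Our examples oscillate at infinity. If \eqref{eq:kasner} is not flat, exactly one component $v_i$ is negative. The \emph{BKL map} of Belinskii, Khalatnikov and Lifshitz \cite{BKL70}, introduced to describe Lorentzian singularities, sends $v$ to the Kasner vector given by
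\[
v_i\longmapsto -v_i\qquad\text{and}\qquad v_k\longmapsto v_k+2v_i\quad\text{for }k\neq i.
\]
We say that an orbit $(w^j)_{j\ge0}$ of this map is \emph{bounded} if there is $c_*>0$ such that each $p^j:=w^j/|w^j|$ has a component at most $-c_*$. For instance, if $\varphi$ is the golden ratio, the exponents $\frac12(-\varphi^{-1},1,\varphi)$ are permuted cyclically at each step.

\begin{theorem}\label{thm:main}
For every bounded BKL orbit $(w^j)_{j\ge0}$, there is a complete simply connected Ricci-flat $4$-manifold $(M,g)$ of infinite energy whose balls about a fixed point satisfy
$$\Vol B_R\asymp \frac{R^2}{\log R}\qquad\text{as }R\to+\infty.$$
It has the following further properties.
\begin{enumerate}
\item Its asymptotic cone is a half-line, and $\sup_{B_R}|\Rm|\asymp\log R$.
\item Outside a compact set, $M$ is a chain of necks $\mathcal N_j\cong[0,1]\times\mathbb T^3$ separated by compact walls. On $\mathcal N_j$ there is a function $t$ comparable to the distance to the base point, such that, as $j\to+\infty$, we have $\max t/\min t\to+\infty$, $|dt|\to1$, and the level tori of $t$ have principal curvatures $(p^j_k+o(1))/t$ for $k=1,2,3$.
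\end{enumerate}
\end{theorem}

Ozuch \cite[Theorem A]{Ozu26} proved that a complete Ricci-flat four-manifold with $b_2<+\infty$ has finite energy. This gives the topological answer to the question above.

\begin{corollary}\label{cor:topology}
There are complete Ricci-flat $4$-manifolds with $\Vol B_R=o(R^2)$ and $b_2=+\infty$.
\end{corollary}

Cheeger and Colding \cite{CC97} showed that a collapsed Ricci limit space does not determine its renormalized measure. The oscillations produce this behavior at the infinity of a single Ricci-flat metric.

\begin{corollary}\label{cor:measure}
The manifolds of Theorem \ref{thm:main} have a unique asymptotic cone as a metric space, but not as a metric measure space.
\end{corollary}

\begin{remark*}
We do not know whether $R^2/\log R$ is the slowest growth compatible with infinite energy.
\end{remark*}

\subsection*{Strategy of proof}

We start from a quotient of the Myers-Korotkin-Nicolai metric, which has a Kasner end. One circle shrinks along this end. Once it is short enough, we replace neighborhoods of $N^2$ parallel copies of it by Schwarzschild metrics. Far from this \emph{wall}, their Newtonian potential is piecewise linear, and its kink changes the exponents by the BKL map. Another circle then starts to shrink, and we repeat. The growth rate of the area of the cross-sections drops by a definite factor at each wall, which produces the logarithm.

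Surgery on a short circle with the Schwarzschild metric is due to Anderson \cite{And92}. Walls governed by the Green function of $\R\times\mathbb T^2$ appear, with Taub-NUT bubbles, in the collapsing K3 metrics of Hein, Sun, Viaclovsky and Zhang \cite{HSVZ}, and positive Einstein metrics collapsing to intervals with Kerr bubbles are constructed in \cite{S4}. In harmonic coordinates, the path followed by our cross-sections is the cosmological billiard of \cite{DHN03}.

We perturb this approximate solution in DeTurck's gauge \cite{DeT83}. A finite symmetry group of order $8N^3$ permutes the bubbles of each wall transitively. As $N\to+\infty$, it reduces the kernels on the two models to static deformations, which we compute in Section \ref{sec:models}. There remain finitely many obstructions per wall. We remove most of them with Brouwer's theorem, running the BKL map backwards so that its instability is harmless, and the others with the Bianchi identity.

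\begin{note*}
Until Section \ref{sec:proofs}, the constants $c,C>0$, including those implicit in $O(\cdot)$ and $\asymp$, depend only on the orbit. The integer $N$ is large, and $o(1)$ tends to zero as $N\to+\infty$, uniformly in all other choices. Greek indices run from $0$ to $3$.
\end{note*}

\renewcommand{\thetheorem}{\thesection.\arabic{theorem}}
\section{Two models and their infinitesimal deformations}\label{sec:models}

A Weyl metric
\begin{equation}\label{eq:weyl}
e^{2\alpha}(d\rho^2+d\zeta^2)+V^2d\tau^2+W^2d\phi^2,\qquad V=e^u,\quad W=\rho e^{-u},
\end{equation}
is Ricci-flat if and only if $u(\rho,\zeta)$ is harmonic on $\R^3$, in cylindrical coordinates, and
\begin{equation}\label{eq:quadrature}
d\alpha=\rho(u_\rho^2-u_\zeta^2)\,d\rho+2\rho u_\rho u_\zeta\,d\zeta-du .
\end{equation}
In our two models, $u$ is the potential of rods of density $\frac12$ on the axis. The field $\partial_\tau$ vanishes on the rods, and $\partial_\phi$ vanishes on the rest of the axis. The functions $\rho u_\rho$ and $u_\zeta$ are locally bounded, except that $u_\zeta=\pm\frac12|\cdot-\,o|^{-1}+O(1)$ near an endpoint $o$ of a rod.

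A single rod gives the Schwarzschild metric. In isotropic coordinates $(z,z',z'')\in\R^3$, of norm $r\ge\frac12$, it is
\[
g_S=\Big(\frac{2r-1}{2r+1}\Big)^2d\tau^2+\Big(1+\frac1{2r}\Big)^4(dz^2+dz'^2+dz''^2),\qquad \tau\in\R/8\pi\Z .
\]
Here $\zeta=z(1+\frac1{4r^2})$ is a smooth harmonic function. Its Hessian is nonzero, is $O(r^{-2})$, and lies in the kernel of the Lichnerowicz Laplacian $\Delta_L$.

The rods $|\zeta-l|\le\delta/2$ for $l\in\Z$, with $0<\delta<1$, give the Myers-Korotkin-Nicolai metric $g_\delta$ \cite{Mye87,KN94,KRWY}. The functions $u$ and $\alpha$ are even and $1$-periodic in $\zeta$, and
\[
u=\delta\log\rho+O(e^{-\rho}),\qquad\alpha=(\delta^2-\delta)\log\rho+O(e^{-\rho})\qquad\text{as }\rho\to+\infty .
\]
For suitable periods of $\tau$ and $\phi$, the metric $g_\delta$ is smooth and complete, and it depends smoothly on $\delta$ up to equivariant diffeomorphisms. Its end is asymptotic to \eqref{eq:kasner} for the Kasner vector $(\delta^2-\delta,\delta,1-\delta)$, with $t$ proportional to $\rho^{1-\delta+\delta^2}$. Up to scale, every Kasner vector with $v_1<0$ has this form.

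On \eqref{eq:kasner}, let $h$ be diagonal in the natural orthonormal frame, with entries $2y_\mu(\theta)$, where $\theta=\log t$. Put $\hat p:=(1,-p)\in\R^4$. The sectional curvatures are $p_i(1-p_i)t^{-2}$ and $-p_ip_kt^{-2}$, and a direct computation gives
\begin{equation}\label{eq:modes}
\Delta_Lh=0\iff\ddot y=2(\hat p\cdot y)\,\hat p,\qquad
t\,(\dv h-\tfrac12d\tr h)(\partial_t)=\dot y_0-\sum_{i=1}^3\dot y_i+2\,\hat p\cdot y .
\end{equation}
The solutions are spanned by $e^{\pm2\theta}\hat p$ and the affine maps into $\hat p^\perp$. For $y=e^{2\theta}\hat p$, the second expression equals $8e^{2\theta}$.

\begin{lemma}\label{lem:kernel}
\begin{enumerate}
\item On $g_S$, let $h=O(r^{-1})$ solve $\Delta_Lh=0$ and be invariant under the translations of $\tau$ and the reflections of $\tau$, $z'$ and $z''$. Then $h$ is a multiple of $\nabla^2\zeta$.
\item On $g_\delta$, consider the solutions $h=O(t)$ of $\Delta_Lh=0$ which are $1$-periodic in $\zeta$ and invariant under the translations of $\tau,\phi$ and the reflections of $\tau,\phi,\zeta$. They form a space of dimension at most $3$.
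\end{enumerate}
\end{lemma}

The first statement goes back to Regge and Wheeler \cite{RW57}. We prove both together.

\begin{proof}
We first reduce to rapidly decaying tensors. If $h$ tends to zero at infinity, then $\tr h$ and $\dv h$ are harmonic and decay, so they vanish. In (1), the flat Laplacian of $h$ is $O(r^{-4})$, so $h=h_0/r+O(r^{-7/4})$ with $h_0$ constant, and $\tr h=0$, $\dv h=0$ force $h_0=0$.

In (2), let $h^\perp$ be $h$ minus its mean in $\zeta$. A period of $\zeta$ has length $O(t/\rho)$, so $|h^\perp|\le C\rho^{-1}\sup_\zeta(|h^\perp|+t|\nabla h^\perp|)$. Alternating this with interior estimates shows that $h^\perp$ decays faster than any power of $t$. By \eqref{eq:modes}, $h=A+B\log t+O(t^{-2})$ with $A,B\in\hat p^\perp$. For two solutions, Green's formula gives $A\cdot B'=A'\cdot B$. The pairs $(A,B)$ thus fill an isotropic subspace of a symplectic $\R^6$, and it suffices to show that $h=O(t^{-2})$ implies $h=0$.

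Suppose now, in both cases, that $h$ is invariant under the translations and the reflection of $\phi$. It then deforms the metric of the orbit space and the functions $V,W$. We denote variations by a dot in this proof. Put $\dot\rho:=\rho(\dot V/V+\dot W/W)$. The Ricci-flat equation implies that $*d(VW)$ is closed on the orbit space, so its variation is closed. This variation is bounded by $C(|h||d\rho|+\rho|\nabla h|)$. In (2), its period vanishes, as we see by letting $\rho\to+\infty$. It is therefore the differential of a locally Lipschitz function $\dot\zeta$ tending to zero at infinity. The field $Y:=\dot\rho\,\partial_\rho+\dot\zeta\,\partial_\zeta$ is $O(r^{-3/4})$ in (1) and $O(t^{-1})$ in (2), and $h-\mathcal L_Yg$ preserves the form \eqref{eq:weyl}, with
\[
\dot u=\dot V/V-\dot\rho\,u_\rho-\dot\zeta\,u_\zeta .
\]
This function is harmonic off the axis. It is locally bounded, apart from poles $\mp\frac12\dot\zeta(o)|\cdot-\,o|^{-1}$ at the endpoints of the rods, so it is harmonic away from these points. It is $O(r^{-7/4})$ in (1), and it is periodic and decays in (2). In both cases, the residues at the two ends of a rod are opposite. In (2) they are also equal by symmetry, so they vanish.

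If the residues vanish, then $\dot u=0$ and $Y$ is locally bounded. By \eqref{eq:quadrature}, $\dot\alpha$ is constant, hence zero. Thus $h=\mathcal L_Yg$ off the axis. Since $\dv h=0$ and the axis has codimension two, an integration by parts gives $\int|h|^2=0$. This proves (2). In (1), it shows that the axisymmetric solutions which are even in $\phi$ form a line.

An axisymmetric solution on $g_S$ which is odd in $\phi$ has the form $2W^2d\phi\,\vartheta$, where $\vartheta$ is a $1$-form on the orbit space and $VW^3{*d\vartheta}$ is constant. The constant is zero because $W$ vanishes on part of the axis. As $h$ also vanishes there, $\vartheta=O(r^{-11/4})$. Hence $\vartheta=d\psi$ with $\psi=O(r^{-7/4})$, so $h=\mathcal L_{\psi\partial_\phi}g$, and $h=0$ as before. Finally, $SO(3)$ acts on the space of solutions $h=O(r^{-1})$ with the symmetries in $\tau$, and every irreducible summand contains an axisymmetric vector. This space is therefore spanned by the rotations of $\nabla^2\zeta$, and (1) follows.
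\end{proof}

\section{The homogeneous skeleton}\label{sec:skeleton}

Given a torsion-free connection $\tilde\nabla$, put
\[
\xi(g):=\tr_g(\nabla^g-\tilde\nabla)\qquad\text{and}\qquad P(g):=\Ric(g)-\tfrac12\mathcal L_{\xi(g)}g .
\]
The operator $P$ is elliptic. At a metric whose Levi-Civita connection is $\tilde\nabla$, its linearization is $\frac12\Delta_L$.

Let $x_0=s\in\R$ and $x_1,x_2,x_3\in\R/N\Z$, and let $G$ be the group generated by the maps $x_i\mapsto-x_i$ and $x_i\mapsto x_i+1$ for $i=1,2,3$. All our tensors are $G$-invariant. For $\beta(s)\in\R^4$, put $g_\beta:=\sum e^{2\beta_\mu}dx_\mu^2$ and $\gamma:=\beta_0-\beta_1-\beta_2-\beta_3$. If $\tilde\nabla$ is the flat connection of these coordinates, then $\xi(g_\beta)=e^{-2\beta_0}\gamma'\partial_s$ and
\begin{equation}\label{eq:F}
P(g_\beta)=-\sum_\mu F_\mu\, e^{2\beta_\mu-2\beta_0}dx_\mu^2,\qquad F_i=\beta_i'',\qquad F_0=\beta_0''-\beta_0'^2+\sum_{i=1}^3\beta_i'^2 .
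\end{equation}
Kasner metrics correspond to $\beta'=(|v|,v)$.

Normalize the orbit so that $|w^0|=1$ and $w^0_1<0$. For $j\ge1$, let $i_j$ be the index of the negative component of $w^{j-1}$. Let $\be^j\in\R^4$ have entry $1$ in position $i_j$ and $-1$ elsewhere, so that $w^j-w^{j-1}$ is $2|w^{j-1}_{i_j}|$ times the last three entries of $\be^j$. If $p_i<0$, the Kasner relations give $|p_i|^{-1}=p_k^{-1}+p_l^{-1}$ and $|p_i|\le\frac13$. It follows that
\begin{equation}\label{eq:orbit}
\tfrac13\le\frac{|w^{j+1}|}{|w^j|}\le1-2c_*\qquad\text{and}\qquad(1+c_*)\,|p^j_{i_{j+1}}|\le p^j_k\le1-\tfrac12c_*^2\quad\text{for }k\ne i_{j+1}.
\end{equation}
Set $L_j:=|w^j|^{-1}\log N$ and $\eta_j:=L_j^{-n}$, where $n\ge4$ is fixed in the proof of Lemma \ref{lem:skeleton}.

We first work with finitely many walls, say $J$. A \emph{parameter} $q$ consists of the numbers
\[
k_{0,i},\qquad c'_j\ \ (0\le j<J),\qquad c_j,\ k^+_{j,i}\ \ (1\le j<J),\qquad k^-_{j,\mu}\ \ (1\le j\le J),
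\]
where $i=1,2,3$ and each number with first index $j$ lies in $[-\eta_j,\eta_j]$. We associate to $q$ a continuous piecewise smooth function $\beta$, the \emph{skeleton}, in three steps.

\emph{Slopes.} Put $v^J:=w^J$ and $k^+_{J,i}:=0$. With $\nu_j:=|v^j|$, define $\sigma_j$ near $2|w^{j-1}_{i_j}|$ and $v^{j-1}$ by descending induction through
\begin{equation}\label{eq:backward}
v^{j-1}_i=v^j_i-\sigma_j(\be^j_i+k^+_{j,i}+k^-_{j,i}),\qquad \sum_iv_i^{j-1}=(1-c_{j-1})\nu_{j-1}.
\end{equation}
For $j=1$, we instead choose $\sigma_1$ so that $(v^0_i-k_{0,i})_i$ is a Kasner vector $\Lambda(\delta^2-\delta,\delta,1-\delta)$, and the second equation defines $c_0$.

\emph{Initial part.} In $g_\delta$, put $\rho=e^{\Lambda s}$, let $x_1=\zeta$ modulo $N$, and let $x_2,x_3$ be the multiples of $\tau,\phi$ with period $N$. Put $s_0:=\log N$. For $s\le s_0+1$, let $g_\beta$ be the Kasner asymptote of $g_\delta$. Let $\chi\ge0$ be a bump of fixed shape and integral $1$ in $(s_0+1,s_0+2)$, and solve $F_\mu=k_{0,\mu}\chi$ on this interval. The final value of $\beta_0'$ has derivative at least $c$ with respect to $k_{0,0}$, so a unique $k_{0,0}=O(\eta_0)$ gives $\beta'(s_0+2)=(\nu_0,v^0)$.

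\emph{Later parts.} On the rest of $[s_j,s_{j+1}]$, put
\begin{equation}\label{eq:slopes}
\beta_i'=v^j_i\qquad\text{and}\qquad\beta_0'=\nu_j\big[1+(c_j'-c_j)\,\psi_j\big(\nu_j(s-s_{j+1})\big)\big],
\end{equation}
where $\psi_j(\theta)$ is $e^{2\theta}$, cut off over a unit interval so that it vanishes for $\theta\le-\sqrt{L_j}$. Then $F=O(\eta_j^2\nu_j^2)$, and $\gamma'/\nu_j$ goes from $c_j$ to $c_j'$. After $s_J$, put $\beta'=(\nu_J,v^J)$. The positions $s_j$ are successively determined by the affine equations
\begin{equation}\label{eq:position}
\gamma(s_j)+2\beta_{i_j}(s_j)=\log(2\sigma_j/N).
\end{equation}
Finally, we define $k^+_{j,0}$ so that the following holds in $\R^4$:
\begin{equation}\label{eq:kink}
\beta'(s_j^+)-\beta'(s_j^-)=\sigma_j(\be^j+k_j^++k_j^-).
\end{equation}

\begin{lemma}\label{lem:skeleton}
For $N$ large and all $J$ and $q$, the skeleton is well defined, and
$$|v^j-w^j|\le C\eta_j|w^j|,\qquad\sigma_j\asymp\nu_j,\qquad |k^+_{j,0}|\le C\eta_j,\qquad D_j:=\nu_j(s_{j+1}-s_j)\asymp L_j .$$
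The heights $H^j_k:=\beta_k(s_j)-\beta_{i_j}(s_j)$ satisfy $2\log N\le H_k^j\asymp L_j$ for $j\ge1$ and $k\notin\{0,i_j\}$.
\end{lemma}

\begin{proof}
Along the exact orbit, the derivative of $|v^{j-1}|-\sum_iv_i^{j-1}$ with respect to $\sigma_j$ is $2|p^{j-1}_{i_j}|\ge2c_*$. By the implicit function theorem, the numbers $d_j:=|v^j-w^j|/|w^j|$ satisfy $d_{j-1}\le C_0(d_j+\eta_{j-1})$, with $C_0$ independent of $n$. By \eqref{eq:orbit}, we can fix $n$ so that $2C_0\eta_j\le\eta_{j-1}$. Then $d_j\le2C_0\eta_j$, and the first three estimates follow.

Up to $s_1$, we have $\beta=s(1,p^0)-(0,0,\log N,\log N)+O(1)$. So \eqref{eq:position} reads $|p^0_1|s_1=\frac32\log N+O(1)$, and $H^1_k=\frac12\log N+p^0_ks_1+O(1)$ for $k=2,3$. By \eqref{eq:orbit}, the claims hold for $D_0$ and $H^1$.

We continue by induction. Since $\eta_jL_j=o(1)$, equation \eqref{eq:position} gives
\begin{equation}\label{eq:heights}
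|p^j_{i_{j+1}}|\,D_j=H^j_{i_{j+1}}+O(1)\qquad\text{and}\qquad H^{j+1}=H^j+D_j\,p^j+O(1).
\end{equation}
As $i_{j+1}\neq i_j$, \eqref{eq:orbit} shows that $H^{j+1}_k\ge H^j_k+H^j_{i_{j+1}}\ge2\log N$ for $k\ne i_{j+1}$.

Let $\pi^j_k:=|w^j|-w^j_k\asymp|w^j|$. We have $\pi^j\cdot p^j=0$, and $\pi^{j+1}$ differs from $\pi^j$ only in position $i_{j+1}$, where $H^{j+1}$ vanishes. Hence $\pi^{j+1}\cdot H^{j+1}=\pi^j\cdot H^j+O(|w^j|)$. Summing gives $\pi^j\cdot H^j\asymp\log N$, that is, $\max_kH^j_k\asymp L_j$.

Since $\pi^j_k\asymp|w^j|$ decays geometrically, every index $k$ occurs among any $C$ consecutive $i_j$. A height increases until its index occurs, and at that step both nonzero heights become at least as large as it. So after at most $C$ steps, the smaller nonzero height exceeds $\max_kH^j_k$. Therefore both nonzero heights are comparable to $L_j$, and so is $D_j$ by \eqref{eq:heights}.
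\end{proof}

\section{Inserting the walls}\label{sec:walls}

Fix $j\ge1$, which we often omit from the notation. Put $m:=Ne^{\beta_{i_j}(s_j)}/8\pi$, rescale the metric by $m^{-2}$, and use the coordinates
\[
z=z_0:=m^{-1}e^{\beta_0(s_j)}(s-s_j)\qquad\text{and}\qquad z_i:=m^{-1}e^{\beta_i(s_j)}x_i .
\]
Then $\tau:=z_{i_j}$ has period $8\pi$. In the other two coordinates $z',z''$, the group $G$ acts with periods $8\pi N^{-1}e^{H^j_k}$, which we call $a\ge b$. By Lemma \ref{lem:skeleton} and \eqref{eq:position},
\begin{equation}\label{eq:ab}
\log a\asymp\log b\asymp L_j\qquad\text{and}\qquad\sigma_j(s-s_j)=\frac{4\pi z}{ab}.
\end{equation}
Let $r$ be the Euclidean distance from $(z,z',z'')$ to the lattice $\{0\}\times a\Z\times b\Z$, let $\Delta_0$ be the flat Laplacian, and set
\[
T:=ab^{1/10},\qquad\eps:=\frac T{ab}=b^{-9/10},\qquad\omega:=\max\{r^{-1},\eps\}.
\]

Let $U$ be the doubly periodic harmonic function with poles $-1/r$ on the lattice such that $U-2\pi|z|/ab\to0$ as $|z|\to+\infty$. Then
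\begin{equation}\label{eq:U}
U=-\frac1r+O(\eps)\quad\text{for }|z|\le12T,\qquad U=\frac{2\pi|z|}{ab}+O(e^{-|z|/a})\quad\text{for }|z|\ge a .
\end{equation}
Indeed, the mean of $U$ in $z''$ is $b^{-1}\log\big(2\cosh\frac{2\pi z}a-2\cos\frac{2\pi z'}a\big)$. At distance at least $b$ from the rows of poles in the direction $z''$, the other Fourier modes have sum $O(b^{-1})$ and decay exponentially at scale $b$. Closer to a row, we apply the maximum principle to the difference between $U$ and the potential of this row alone, which is $-1/r+O(b^{-1})$ by scaling. Derivative estimates follow from harmonicity.

Cut off the last error in \eqref{eq:U} on $T/4\le|z|\le T/2$, and call the result $\tilde U$. Let $\Theta(z)=T\Theta_1(z/T)$, where $\Theta_1$ is a fixed smooth function equal to $0$ on $(-\infty,\frac32]$ and to the identity on $[2,+\infty)$. With $\bar v:=\beta'(s_j^-)/\sigma_j+\frac12\be^j+k_j^-$, define
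\[
g_{\rm lin}:=\sum_\mu\big(1+2\tilde U\be^j_\mu+2\ell_\mu\big)dz_\mu^2,\qquad
\ell:=\frac{4\pi}{ab}\big(\bar vz+k_j^+\Theta(z)+k_j^-\Theta(-z)\big).
\]
By \eqref{eq:kink} and \eqref{eq:ab}, $g_{\rm lin}=m^{-2}g_\beta+O(\eps^2)$ on $2T\le|z|\le4T$. By \eqref{eq:U}, $g_{\rm lin}=g_S+O(\eps)$ on $\eps^{-1/2}\le r\le2\eps^{-1/2}$. Both estimates hold with derivatives at scale $r$.

We now define the approximate solution $\bar g$ by interpolating with invariant cutoffs. It equals $g_\delta$ for $s\le s_0-4$, and $g_\beta$ for $s\ge s_0-3$ outside the regions $|z|\le4T$. In such a region, it equals $m^2g_S$ where $r\le\eps^{-1/2}$, and $m^2g_{\rm lin}$ where $r\ge2\eps^{-1/2}$ and $|z|\le3T$. Topologically, this performs a surgery on $N^2$ circles for each $j$. We stop at the level $z=T$ of the last wall, and obtain a compact $G$-manifold $M_J$ with boundary.

Let $\tilde\nabla$ be the Levi-Civita connection of $\bar g$ where $s\le s_0$ or $r\le\eps^{-1/2}$. Let it be the flat connection where $s\ge s_0+1$ and $r\ge2\eps^{-1/2}$. In between, we interpolate between the flat connection and that of $g_\beta$ or $g_S$.

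Put $t:=e^{\beta_0}/\nu_j$ for $s_j\le s<s_{j+1}$. We use the formula for $j=0$ down to $s=1$, and extend $t$ by a constant. The manifold $M_J$ is the union of the \emph{core} $\{s\le s_0\}$, of index $0$, the \emph{walls} $\{|z|\le T\}$, and the \emph{necks} $\mathcal N_j$, where $\mathcal N_j$ precedes the wall $j+1$. We define a scale $\varrho$ and extend the weight $\omega$ by
\[
\begin{array}{lll}
\varrho=t,&\omega=t/t(s_0)&\text{on the core,}\\
\varrho=mr,&\omega=\max\{r^{-1},\eps\}&\text{on a wall,}\\
\varrho=t\omega,&\omega=\min\{1,\ \nu_j(s-s_j),\ \nu_j(s_{j+1}-s)\}&\text{on }\mathcal N_j,
\end{array}
\]
omitting the term $\nu_0(s-s_0)$. Since $t\asymp mab$ near a wall, these definitions match up to bounded factors. Denote by $|h|_l$ the scale-invariant $C^{l,1/2}$ norm of $h$ on a ball of radius $c\varrho$, lifted by the exponential map. At this scale, the curvature of $\bar g$, the tensor $\nabla^{\bar g}-\tilde\nabla$ and their derivatives are bounded, so Schauder estimates hold uniformly. With $j$ the index of the piece containing the point, set
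\[
\|h\|:=\sup\frac{|h|_4}{\eta_j\,\omega}\qquad\text{and}\qquad\|f\|':=\sup\frac{L_j^2\,\varrho^2|f|_2}{\eta_j\,\omega^{3/2}} .
\]

Let $\mathcal T$ be the union of the necks and of the regions $s_0-2\le s\le s_0$ and $T/2\le|z|\le T$. There, $\bar g$ and $\tilde\nabla$ are invariant under all translations of $x_1,x_2,x_3$. We write $\langle h\rangle$ for the mean of $h$ under these translations. By the reflections in $G$, the mean of a symmetric $2$-tensor is diagonal, and that of a vector field is parallel to $\partial_s$.

A unit cell of a level torus in $\mathcal T$ has diameter at most $e^{-cL_j}\varrho$. This holds near the walls because $a/T=b^{-1/10}$, near $s_0$ because $\rho\asymp N^\Lambda$, and in between because $e^{\beta_i}/t$ decreases. Therefore
\begin{equation}\label{eq:osc}
|h-\langle h\rangle|\le\eta_j\sup|h|_1\qquad\text{on each level of }\mathcal T .
\end{equation}
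For a metric $g$ on $\mathcal T$, put $\Gamma(g):=te^{\beta_0}\,ds\langle\xi(g)\rangle$, a function of $s$. Thus $\Gamma(g_\beta)=\gamma'/\nu_j$. For $k=(k_0,k_j^\pm)\in\R^{8J}$, where $k_J^+$ is omitted, put
\[
B(k):=-\chi\sum_\mu k_{0,\mu}\,e^{2\beta_\mu-2\beta_0}dx_\mu^2-\sum_{j,\pm}\frac{4\pi}{ab}\,\Theta''(\pm z)\sum_\mu k^\pm_{j,\mu}\,dz_\mu^2 .
\]

\begin{lemma}\label{lem:error}
For the vector $k$ of the skeleton, $\|P(\bar g)-B(k)\|'=o(1)$. Moreover, $\Gamma(\bar g)(s_0)=0$.
\end{lemma}

\begin{proof}
We estimate $\varrho^2|P(\bar g)-B(k)|_2$. On the core, it vanishes except near $s_0$, where it is $O(e^{-\rho/2})$. Where $\bar g=g_\beta$, it is $O(\eta_j^2)$ by \eqref{eq:F}. Here we use that $\xi(\bar g)=0$ on $[s_0,s_0+1]$ for both connections.

Near a wall, the error vanishes for $r\le\eps^{-1/2}$. The term of order $r^{-1}$ in $g_S$ is in harmonic gauge, so $\xi(g_S)=O(r^{-3})$ for the flat connection. Hence the error is $O(\eps)=O(\omega^2)$ for $\eps^{-1/2}\le r\le2\eps^{-1/2}$. On the rest of $|z|\le4T$, we have $P(\bar g)=-\frac12\Delta_0\bar g+O(\omega^2r^{-2})=B(k)+O(\omega^2r^{-2})$ in the rescaled coordinates. In these two regions, $\omega\le C\eps^{1/2}\le e^{-cL_j}$. The lemma follows because $\eta_jL_j^2=o(1)$.
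\end{proof}

We will need barriers near the walls. The level sets of $r$ in one cell have area at most $C\min\{r^2,br\}$, and $\eps^{3/2}b\log T=o(1)$. Integrating over one cell of the slab $|z|\le6T$, we get
\begin{equation}\label{eq:mass}
\int_{r\ge1}\omega^{3/2}r^{-2}\le C\qquad\text{and}\qquad\int_{r\ge R}\omega^2r^{-2}\le \frac CR+o(1).
\end{equation}

\begin{lemma}\label{lem:barrier}
Let $T\le T'\le6T$ and $R\ge1$. Let $y$ be a function on $\{r\ge R,\ |z|\le T'\}$ such that $|\Delta_0y|\le A\omega^{3/2}r^{-2}$, and $|y|\le A\omega$ on the boundary. Then $|y|\le CA\omega$, with $C$ independent of $R$.
\end{lemma}

\begin{proof}
By \eqref{eq:U}, the harmonic function $\Phi_0:=C\eps-U$ is comparable to $\omega$ on $|z|\le12T$. Let $\Phi$ be the convolution of $\Phi_0$ with the restriction of $\omega^{3/2}r^{-2}$ to one cell of $\{r\ge1,\ |z|\le6T\}$. At a point $x$, the ball of radius $\min\{r(x)/2,\eps^{-1}\}$ contributes $O(\omega^{3/2})$ to $\Phi$, and its complement contributes $O(\omega)$ by \eqref{eq:mass}. Since $-\Delta_0\Phi=4\pi\omega^{3/2}r^{-2}$, the maximum principle gives $|y|\le CA(\Phi_0+\Phi)\le CA\omega$.
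\end{proof}

\section{Inverting the linearized operator}\label{sec:linear}

Let $K$ be the product of $\nabla^2\zeta$ with a nonzero radial bump, nonnegative and compactly supported on $g_S$. Let $K_j$ be the sum of the copies of $K$ in the $N^2$ Schwarzschild regions of the wall $j$. As $N\to+\infty$, $\delta$ converges to the value $\delta_*$ given by $w^0$. Choose three independent tensors $K_0^1,K_0^2,K_0^3$ on $g_{\delta_*}$, with the symmetries of Lemma \ref{lem:kernel}(2) and compact support modulo the period, such that no nonzero element of the space in that statement is orthogonal to all three. We regard them as tensors on the core.

Let $\mathcal X$ be the space of triples $(h,\tilde k,\lambda)$, where $\tilde k\in\R^{8J}$, $\lambda\in\R^J$, and $h\in C^{4,1/2}$ is a symmetric $2$-tensor such that
\[
h=0\text{ on }\partial M_J,\qquad\langle h\rangle=0\text{ on every level }z=\pm T,\qquad h\perp K_0^1,K_0^2,K_0^3,K_1,\dots,K_J\text{ in }L^2 .
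\]
Its norm is $\|h\|+\sup_j\eta_j^{-1}(|\tilde k_j|+|\lambda_j|)$. Denoting by $P'$ and $\Gamma'$ the linearizations at $\bar g$, define
\[
\mathcal P(h,\tilde k,\lambda):=\Big(P'h-B(\tilde k)-\sum_j\lambda_jK_j,\ (\Gamma'h)(s_0)\Big)=:(f,f_0),
\]
and give the target $C^{2,1/2}\times\R$ the norm $\|(f,f_0)\|':=\|f\|'+L_0^2\eta_0^{-1}|f_0|$.

\begin{proposition}\label{prop:linear}
For $N$ large and all $J$ and $q$, the operator $\mathcal P$ is invertible and $\|\mathcal P^{-1}\|\le C$.
\end{proposition}

\begin{proof}
The Dirichlet problem for $P'$ on invariant tensors has index zero. We imposed $4(2J-1)+J+3$ conditions, and added $9J$ unknowns and one equation. So $\mathcal P$ has index zero, and we only need an a priori estimate. Let $A$ be the norm of $(h,\tilde k,\lambda)$, and put
\[
E_j:=\eta_jL_j^{-2}\|(f,f_0)\|'+\eta_j^2A,\qquad\text{so that }E_j\asymp E_{j+1}.
\]
We claim that on the pieces of index $j$,
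\begin{equation}\label{eq:claim}
\omega^{-1}|h|+|\tilde k_j|+|\lambda_j|\le CL_j^2E_j .
\end{equation}
Schauder estimates then give $A\le C\|(f,f_0)\|'+o(1)A$, which proves the proposition. On $\mathcal T$, we denote by $2y_\mu$ the entries of $\langle h\rangle$ in the orthonormal frame, and a dot is the derivative in $\theta:=\nu_j(s-s_j)$.

\emph{The core.} We show that $\sup\omega^{-1}|h|\le CE_0$ on the core. Otherwise, there is a sequence with $N\to+\infty$ along which this supremum is $1$ and $E_0\to0$. Take points where $|h|\ge\omega/2$, and divide $h$ by the value of $\omega$ there.

If $t$ stays bounded at these points, a subsequence converges to a nonzero solution $h=O(t)$ of $\Delta_Lh=0$ on $g_{\delta_*}$. It is invariant under the translations of $\tau$ and $\phi$, because $G$ contains those of order $N$. This contradicts the choice of $K_0^1,K_0^2,K_0^3$.

If $t\to+\infty$, the cells become small compared with $t$. So $h-\langle h\rangle\to0$, by interior estimates away from $s_0$ and by \eqref{eq:osc} near $s_0$. After a translation in $\theta$, the means converge in $C^1_{\rm loc}$ to a nonzero solution $y=O(e^\theta)$ of \eqref{eq:modes}, on $\R$ or on a half-line $(-\infty,\theta_0]$. There is no such solution on $\R$. On a half-line, $y$ is a multiple of $e^{2\theta}\hat p$. But $f_0\to0$ makes the second expression in \eqref{eq:modes} vanish at $\theta_0$, so $y=0$, a contradiction.

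The averaged equation is a linear ODE with bounded coefficients on $[s_0-1,s_0+1]$, so we also get $|y|+|\dot y|\le CE_0$ on this interval.

\emph{The walls.} Let $A_j:=\sup\omega^{-1}|h|+|\lambda_j|$ on the wall $j$. For $r\ge R$, with $R$ large, we have $P'h=-\frac12\Delta_0h+O(\omega r^{-2}|h|_2)$ in the rescaled coordinates. Schauder estimates give $|h|_2\le C\omega(A_j+E_j)$ on $|z|\le T/2$. On the rest of the wall, $\omega^{-1/2}|h|_2\le\eps^{1/2}\eta_jA\le E_j$. Hence
$$|\Delta_0h|\le C(E_j+R^{-1/2}A_j)\,\omega^{3/2}r^{-2}\qquad\text{for }r\ge R .$$
By \eqref{eq:osc}, $|h|\le CE_j\omega$ on $|z|=T$. We apply Lemma \ref{lem:barrier} to each component of $h$ and fix $R$ large, to obtain
\begin{equation}\label{eq:concentrate}
A_j\le C\Big(E_j+\sup_{r\le R}|h|+|\lambda_j|\Big).
\end{equation}
Suppose that $A_j=1$ and $E_j\to0$ along a sequence with $N\to+\infty$. In the limit, we obtain $h=O(r^{-1})$ on $g_S$ with $\frac12\Delta_Lh=\lambda K$ and $h\perp K$, and $(h,\lambda)\ne0$ by \eqref{eq:concentrate}. As on the core, $h$ is invariant under the translations of $\tau$. Pairing the equation with $\nabla^2\zeta=O(r^{-2})$ gives $\lambda=0$, and Lemma \ref{lem:kernel}(1) gives $h=0$. This contradiction proves that $A_j\le CE_j$. The averaged equation on $T/2\le|z|\le T$ then gives $|\dot y|\le CE_j$ at $z=\pm T$.

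\emph{The necks.} By \eqref{eq:osc}, it suffices to estimate $y$. Near the end of $\mathcal N_j$ where $z\ge T$, subtract $\frac{4\pi}{ab}\tilde k_j^+(\Theta(z)-z)$ from $y$, and extend the result affinely down to $z=0$. Make the symmetric change at the other end, with $\tilde k^-_{j+1}$. For $j=0$, we only change the far end, and we start at $s_0+1$. Call the resulting $C^{1,1}$ function $\tilde y$.

Since $y=0$ and $|\dot y|\le CE_j$ at $z=\pm T$, the value of $\tilde y$ at the center of an adjacent wall is $O(\eps E_j)$, with the $\eps$ of this wall. The subtraction removes the terms in $\Theta''$ from the averaged equation, and linearizing \eqref{eq:F} gives
\[
\ddot{\tilde y}_i=\varphi_i,\qquad\ddot{\tilde y}_0-2\dot{\tilde y}_0+2\sum_ip^j_i\,\dot{\tilde y}_i=\varphi_0,\qquad\int|\varphi|\,d\theta\le CL_jE_j ,
\]
with the additional terms $-\nu_0^{-2}\tilde k_{0,\mu}\chi$ on the left if $j=0$. To check the bound on $\varphi$, note that $f$ contributes $O(E_j\omega^{-1/2})$. The difference between $\dot\beta$ and $(1,p^j)$, and the terms in $F$, contribute $O(\eta_j^2A)$. The regions $|z|\le4T$ contribute $O(\eta_jA)$ on intervals of length $O(\eps)$.

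Integrating once, we find constants $\kappa_\mu$ such that
\[
\dot{\tilde y}_i=\kappa_iS+O(L_jE_j),\qquad\dot{\tilde y}_0-2\tilde y_0+2\sum_ip_i^j\,\tilde y_i=\kappa_0S+O(L_jE_j).
\]
Here $S=1$ if $j\ge1$. If $j=0$, then $S$ is the primitive of $\chi$ increasing from $0$ to $1$, and $\kappa=\tilde k_0/\nu_0$. Recall that $\tilde y=O(E_j)$ at both ends. Integrating the first equation over the neck gives $\kappa_i=O(L_jE_j)$, hence $\tilde y_i=O(L_j^2E_j)$. Integrating the second one against $e^{-2\theta}$ gives $\kappa_0=O(L_j^2E_j)$. Solving it from the far end then gives $|\tilde y|+|\dot{\tilde y}|\le CL_j^2E_j$.

With the values at the ends, this implies $|\tilde y|\le CL_j^2E_j\omega$ on $\mathcal N_j$. Comparing $\dot{\tilde y}$ with $\dot y$ at $z=\pm T$ bounds $\tilde k_j^+$ and $\tilde k^-_{j+1}$. This proves \eqref{eq:claim}.
\end{proof}

\section{Removing the obstructions}\label{sec:obstructions}

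\begin{proposition}\label{prop:brouwer}
For $N$ large, there are an approximate solution $(M,\bar g)$ with infinitely many walls, satisfying the estimates of Sections \ref{sec:skeleton} and \ref{sec:walls}, and a smooth metric $g$ on $M$ with $\|g-\bar g\|=o(1)$, such that
\begin{equation}\label{eq:reduced}
P(g)=B(\hat k)+\sum_j\lambda_jK_j\qquad\text{and}\qquad\Gamma(g)=0\quad\text{at }s_0\text{ and at every level }z=\pm5T .
\end{equation}
All components of $\hat k$ vanish, except possibly $\hat k_{0,0}$ and the $\hat k^+_{j,0}$. We denote these by $\hat k_j$ for $j\ge0$. They satisfy $|\hat k_j|\le C\eta_j$.
\end{proposition}

\begin{proof}
Fix $J$ and $q$. The remainder $Q(h):=P(\bar g+h)-P(\bar g)-P'h$ satisfies
$$\varrho^2|Q(h)-Q(h')|_2\le C(|h|_4+|h'|_4)\,|h-h'|_4 .$$
Since $\omega\le C$, its Lipschitz constant from the unit ball of $\|\cdot\|$ to $\|\cdot\|'$ is at most $C\sup_j\eta_jL_j^2=o(1)$. The same holds for the remainder of $\Gamma(\cdot)(s_0)$. By Lemma \ref{lem:error}, Proposition \ref{prop:linear} and the contraction principle, there is a unique $(h,\tilde k,\lambda)$ in the unit ball of $\mathcal X$ such that $g=\bar g+h$ satisfies
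\[
P(g)=B(k+\tilde k)+\sum_j\lambda_jK_j\qquad\text{and}\qquad\Gamma(g)(s_0)=0 .
\]
It has norm $o(1)$. For fixed $J$, all the data depend continuously on $q$ once the manifolds $M_J$ are identified by equivariant diffeomorphisms, so the solution does too.

To each component of $q$ we attach a defect. For a component of $k$, it is the same component of $k+\tilde k$. For $c_j$, it is $\Gamma(g)$ at the level $z=5T$ of the wall $j$. For $c_j'$, it is $\Gamma(g)$ at the level $z=-5T$ of the wall $j+1$. By \eqref{eq:slopes} and the bound on $(h,\tilde k)$, each defect differs from the corresponding component of $q$ by $o(\eta_j)$. Subtracting the defects from $q$ therefore maps the box of parameters continuously to itself. By Brouwer's theorem, all defects vanish for some $q$.

We now fix $N$ and let $J\to+\infty$. For each $j$, the parameters, the vector $v^j$ and the multipliers of index $j$ stay in compact sets, and the bound on $h$ is uniform. A diagonal subsequence converges, with local $C^4$ convergence of the metrics. The limit satisfies \eqref{eq:reduced}, and it is smooth by elliptic regularity.
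\end{proof}

\begin{proposition}\label{prop:bianchi}
For $N$ large, the metric $g$ of Proposition \ref{prop:brouwer} is Ricci-flat.
\end{proposition}

\begin{proof}
Write $\xi=\xi(g)$ and $\Gamma=\Gamma(g)$. Applying $\mathcal B:=2\dv_g-d\tr_g$ to \eqref{eq:reduced}, the Bianchi identity gives
\begin{equation}\label{eq:bianchi}
\Delta\xi+\Ric(\xi)=-\mathcal B\Big(B(\hat k)+\sum_j\lambda_jK_j\Big).
\end{equation}
We regard this as a linear equation for $(\xi,\hat k,\lambda)$. The number $A:=\sup_{\mathcal T}t|\xi|_2+\sup_j|\hat k_j|$ is finite, because $\varrho\asymp t\omega$ on $\mathcal T$. We will show that $A\le o(1)A$.

\emph{The core.} Here $\Ric=\frac12\mathcal L_\xi g$, so $\Delta|\xi|^2+\xi(|\xi|^2)=2|\nabla\xi|^2$, as in \cite{FLW11}. Since $\Gamma(s_0)=0$, \eqref{eq:osc} and the maximum principle give $t(s_0)|\xi|\le o(1)A$ on the core.

\emph{The necks.} Consider the interval between the two zeros of $\Gamma$ prescribed in $\mathcal N_j$, extended down to $s_0-1$ if $j=0$. On \eqref{eq:kasner}, we have
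$$\Delta(t^{-1}\Gamma\partial_t)=t^{-3}(\ddot\Gamma-2\dot\Gamma)\partial_t\qquad\text{and}\qquad\mathcal B(t^{-2}\chi\,dt^2)=t^{-3}\dot\chi\,dt .$$
Replacing the Kasner metric by $g_\beta$ changes the lower order coefficients by $O(\eta_j)$, and $|g-g_\beta|_4\le\eta_j\omega$. So the mean of \eqref{eq:bianchi} reads
$$\ddot\Gamma-2\dot\Gamma=\nu_0^{-2}\hat k_0\,\dot\chi+O(\eta_jA\,\omega^{-1}),$$
where $\chi=0$ if $j\ge1$. As $\int\omega^{-1}d\theta\le CL_j$, there is a constant $\kappa$ such that
$$\dot\Gamma-2\Gamma=\kappa+\nu_0^{-2}\hat k_0\,\chi+o(1)A .$$
If $j\ge1$, integrating against $e^{-2\theta}$ between the zeros gives $\kappa=o(1)A$. If $j=0$, the bound on $\kappa$ follows from $\Gamma=o(1)A$ on $[s_0-1,s_0]$, and the same integration gives $\hat k_0=o(1)A$. Solving from the far end and using \eqref{eq:osc}, we get on this interval
\begin{equation}\label{eq:neck-gauge}
|\Gamma|+|\dot\Gamma|+t|\xi|\le o(1)A .
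\end{equation}

\emph{The walls.} We work in the metric $m^{-2}g$ and put $X:=T\,\xi(m^{-2}g)$, so that $|X|/\eps\asymp t|\xi|$ on $|z|\le6T$. Define
\[
A_j:=\sup_{|z|\le5T}\frac{|X|}\omega+T|\lambda_j|+|\hat k_j|\qquad\text{and}\qquad
A_j':=\sup_{5T\le|z|\le6T}\frac{|X|+T|\partial_z\langle X\rangle|}\eps .
\]
We claim that $A_j\le CA_j'$. Otherwise, by linearity, we can assume that $A_j=1$ and $A'_j\to0$ along a sequence with $N\to+\infty$. Schauder estimates give $|X|_2\le C\omega$ on $|z|\le5T$. For the flat metric, $\mathcal B(\Theta''dz^2)=\Theta'''dz$. So by \eqref{eq:bianchi}, the field $\tilde X:=X-4\pi\eps\hat k_j\Theta'(z)\partial_z$ satisfies
\begin{equation}\label{eq:flat-gauge}
|\Delta_0\tilde X|\le C\omega^2r^{-2}\qquad\text{on }\Omega:=\{r\ge R,\ |z|\le5T\}
\end{equation}
for large $R$. Along a subsequence, $T\lambda_j\to\lambda$, and $X$ converges to a solution $X_\infty=O(r^{-1})$ of $\Delta X_\infty=-\lambda\mathcal BK$ on $g_S$.

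Integrate the $z$-component of $\Delta_0\tilde X$ over one cell of $\Omega$. The flux through $|z|=5T$ is $O(ab\,\eps T^{-1}A_j')=O(A_j')$. By \eqref{eq:mass}, the flux of the $z$-component of $X_\infty$ through $r=R$ is therefore $O(R^{-1})$. Green's formula with the harmonic field $\nabla\zeta$ shows that this flux tends to $2\lambda\int g_S(K,\nabla^2\zeta)$ as $R\to+\infty$. Hence $\lambda=0$, and $X_\infty=0$ by the maximum principle.

Next, integrate the same component against $z$. The levels $|z|=5T$ contribute $32\pi^2T\hat k_j+O(TA_j')$, the level $r=R$ contributes $O(R)$, and the integral is at most $T(CR^{-1}+o(1))$ by \eqref{eq:mass}. Dividing by $T$, then letting $N\to+\infty$ and $R\to+\infty$, we find that $\hat k_j\to0$.

Finally, Lemma \ref{lem:barrier} and \eqref{eq:flat-gauge} give $\limsup\,\sup_\Omega\omega^{-1}|\tilde X|\le CR^{-1/2}$. For $R$ large, this contradicts $A_j=1$ and proves the claim.

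By \eqref{eq:neck-gauge}, $A_j\le CA_j'\le o(1)A$. We have now bounded the $\hat k_j$, and $t|\xi|$ on a neighborhood of $\mathcal T$, by $o(1)A$. Schauder estimates for \eqref{eq:bianchi} give $A\le o(1)A$, so $A=0$. The estimates above then show that $\xi$, $\hat k$ and $\lambda$ vanish identically, and \eqref{eq:reduced} becomes $\Ric(g)=0$.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

We fix a large $N$, on which constants may now depend. From now on, $o(1)$ refers to $j\to+\infty$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $(M,g)$ be the Ricci-flat manifold of Proposition \ref{prop:bianchi}.

\emph{Topology and energy.} Before the surgeries, the fundamental group is generated by the $x_1$-circle, since $\partial_\tau$ and $\partial_\phi$ have zeros. Surgery on circles passes to a quotient of this group, and the first wall kills the $x_1$-circle. So $M$ is simply connected. Every wall contains a region which is $C^2$-close, after rescaling, to a fixed compact part of $g_S$. The energy is scale-invariant, so it is infinite.

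\emph{Volume.} Since $\sum\eta_jD_j<+\infty$, the function $\gamma$ converges as $s\to+\infty$. By \eqref{eq:position}, the scale $m$ of the wall $j$ satisfies $m^2\asymp\nu_j$, so the regions $r\le1$ have finite total volume. Outside these regions and a compact set, $g$ is uniformly equivalent to $g_\beta$. The level tori have diameter $o(t)$, and by \eqref{eq:slopes} the distance to a base point is comparable to $\int^se^{\beta_0}ds\asymp t$. Hence $g$ is complete and its asymptotic cone is a half-line.

For $s_j\le s\le s_{j+1}$, Lemma \ref{lem:skeleton} and \eqref{eq:orbit} give $\log t\asymp L_j\asymp\nu_j^{-1}$. The area of a level torus for $g_\beta$ is therefore
\begin{equation}\label{eq:area}
N^3e^{-\gamma}e^{\beta_0}\asymp\nu_j\,t\asymp\frac t{\log t},
\end{equation}
and integrating gives $\Vol B_R\asymp R^2/\log R$.

\emph{Curvature and necks.} We have $|\Rm|\le C\varrho^{-2}\le C\nu_j^{-1}\asymp\log t$ on the pieces of index $j$, and this order is attained in the Schwarzschild regions. This proves (1). On $\mathcal N_j$, we have $|g-\bar g|+t|\nabla(g-\bar g)|\le C\eta_j$. The level tori of $\bar g$ have principal curvatures $(p^j_k+O(\eta_j))/t$, and $D_j\to+\infty$. This proves (2).
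\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:topology}]
The manifolds of Theorem \ref{thm:main} have infinite energy, so $b_2(M)=+\infty$ by \cite[Theorem A]{Ozu26}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:measure}]
On $\mathcal N_j$, the metric $g$ is $(1+o(1))g_\beta$, and the walls have negligible relative width and volume. By \eqref{eq:area}, the area of the level tori is asymptotically proportional to $e^{\beta_0}$. The derivative of $e^{\beta_0}$ with respect to arclength is $\beta_0'=(1+o(1))\nu_j$. Rescaling at the middle of $[s_j,s_{j+1}]$ therefore gives a limit density proportional to $R$ on the half-line. Rescaling at $s_j$ gives, along a subsequence, a piecewise linear density whose slope is multiplied at one point by $\lim\nu_j/\nu_{j-1}\in[\frac13,1-2c_*]$. These two measures are not proportional.
\end{proof}

\begin{thebibliography}{KRWY}

\bibitem[And92]{And92} M. T. Anderson, \emph{Hausdorff perturbations of Ricci-flat manifolds and the splitting theorem}, Duke Math. J. 68 (1992).

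\bibitem[AKL89]{AKL89} M. T. Anderson, P. B. Kronheimer and C. LeBrun, \emph{Complete Ricci-flat K\"ahler manifolds of infinite topological type}, Comm. Math. Phys. 125 (1989).

\bibitem[BKL70]{BKL70} V. A. Belinskii, I. M. Khalatnikov and E. M. Lifshitz, \emph{Oscillatory approach to a singular point in the relativistic cosmology}, Adv. Phys. 19 (1970).

\bibitem[CC97]{CC97} J. Cheeger and T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. 46 (1997).

\bibitem[DHN03]{DHN03} T. Damour, M. Henneaux and H. Nicolai, \emph{Cosmological billiards}, Class. Quantum Grav. 20 (2003).

\bibitem[DeT83]{DeT83} D. DeTurck, \emph{Deforming metrics in the direction of their Ricci tensors}, J. Differential Geom. 18 (1983).

\bibitem[Ein26]{S4} \emph{Einstein metrics on the four-sphere from Kerr}, preprint, arXiv:2612.45232.

\bibitem[FLW11]{FLW11} P. Figueras, J. Lucietti and T. Wiseman, \emph{Ricci solitons, Ricci flow, and strongly coupled CFT in the Schwarzschild Unruh or Boulware vacua}, Class. Quantum Grav. 28 (2011).

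\bibitem[Got94]{Got94} R. Goto, \emph{On hyper-K\"ahler manifolds of type $A_\infty$}, Geom. Funct. Anal. 4 (1994).

\bibitem[Hat11]{Hat11} K. Hattori, \emph{The volume growth of hyper-K\"ahler manifolds of type $A_\infty$}, J. Geom. Anal. 21 (2011).

\bibitem[HSVZ22]{HSVZ} H.-J. Hein, S. Sun, J. Viaclovsky and R. Zhang, \emph{Nilpotent structures and collapsing Ricci-flat metrics on the K3 surface}, J. Amer. Math. Soc. 35 (2022).

\bibitem[KRWY24]{KRWY} M. Khuri, M. Reiris, G. Weinstein and S. Yamada, \emph{Gravitational solitons and complete Ricci flat Riemannian manifolds of infinite topological type}, Pure Appl. Math. Q. 20 (2024).

\bibitem[KN94]{KN94} D. Korotkin and H. Nicolai, \emph{A periodic analog of the Schwarzschild solution}, arXiv:gr-qc/9403029.

\bibitem[Mye87]{Mye87} R. C. Myers, \emph{Higher-dimensional black holes in compactified space-times}, Phys. Rev. D 35 (1987).

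\bibitem[Ozu26]{Ozu26} T. Ozuch, \emph{Energy and topology of Ricci-flat $4$-manifolds}, arXiv:2611.33132.

\bibitem[RW57]{RW57} T. Regge and J. A. Wheeler, \emph{Stability of a Schwarzschild singularity}, Phys. Rev. 108 (1957).

\bibitem[Str26]{GI26} \emph{On the structure and asymptotic geometry of gravitational instantons}, preprint, arXiv:2612.10407.

\bibitem[SZ24]{SZ24} S. Sun and R. Zhang, \emph{Collapsing geometry of hyperk\"ahler 4-manifolds and applications}, Acta Math. 233 (2024).

\end{thebibliography}

\end{document}
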